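\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}

\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbf}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathbf K}
\newcommand{\PP}{\mathbf P}
\newcommand{\T}{\mathbf T}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Schur's Conjecture in Several Variables]{On Schur's Conjecture for Polynomial Mappings in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that an indecomposable exceptional polynomial mapping in $n\ge 2$ variables which is regular at infinity has prime degree $\ell$ and is, up to polynomial changes of coordinates, the mapping $P_{\mf g}^\ell$ attached to a simple complex Lie algebra $\mf g$ of rank $n$.
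\end{abstract}

\maketitle

A polynomial mapping $f=(f_1,\ldots,f_n)$ in $n$ variables over a number field $\K$ is \emph{exceptional} if its reduction permutes $\F_{\mf p}^n$ for infinitely many primes $\mf p$ of $\K$. For $n=1$ these mappings are described by Schur's conjecture, proved by Fried \cite{Fried} (see also \cite{Turnwald}): an indecomposable exceptional polynomial has prime degree, and is a power or a Chebyshev polynomial up to linear changes over $\C$. Lidl and Wells \cite{LW} found examples for every $n$, related to the Lie algebras $A_n$, and conjectured an analogue of Schur's statement. K\"u\c{c}\"uksakall{\i} disproved their conjecture using $B_2$ and $G_2$ \cite{Ku16}. He then showed that every simple Lie algebra yields exceptional mappings, and suggested that these, with the linear ones, account for all exceptional mappings \cite{Ku17}. Later work, such as \cite{IK,AACK}, concerns particular families. We know of no classification theorem for any $n\ge2$.

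In this paper we prove the analogue of Fried's theorem in every dimension, for mappings that are regular at infinity. It confirms the suggestion of \cite{Ku17} for the indecomposable mappings in this class. Without some hypothesis the suggestion is false, as we explain at the end.

Let $\mf g$ be a simple complex Lie algebra of rank $n$, with Cartan subalgebra $\mf h$, Weyl group $W$, coroot lattice $L\subset\mf h$ and fundamental weights $\omega_1,\ldots,\omega_n$. For a dominant weight $\mu$ put
\[ m_\mu(z)=\sum_{\nu\in W\mu}e^{2\pi i\nu(z)}. \]
These functions form a basis of the $W$-invariant regular functions on the torus $\mf h/L$, and $\varPhi_{\mf g}=(m_{\omega_1},\ldots,m_{\omega_n})$ identifies the quotient of this torus by $W$ with $\C^n$ \cite[VI, \S3.4]{Bourbaki}. The first assertion below is due to Veselov and to Hoffman and Withers, and the second to K\"u\c{c}\"uksakall{\i}.

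\begin{theorem}[\cite{Veselov}, \cite{HW}, \cite{Ku17}]\label{known}
For each $k\ge1$ there is a polynomial mapping $P_{\mf g}^k$ with integer coefficients such that $\varPhi_{\mf g}(kz)=P_{\mf g}^k(\varPhi_{\mf g}(z))$. It permutes $\F_p^n$ if $k$ is prime to $p^s-1$ whenever $s$ is the order of an element of $W$.
\end{theorem}

Give the variables $x_1,\ldots,x_n$ positive integer weights $w_1,\ldots,w_n$ with greatest common divisor $1$, and write $\deg_w$ for the weighted degree. We call $f$ \emph{regular of degree $d\ge2$} if, for some choice of weights,
\[ f_i=F_i+(\text{terms of lower weighted degree}), \]
where $F_i$ is weighted homogeneous of degree $dw_i$ and has no linear term, and $F_1,\ldots,F_n$ have no common zero except the origin. For equal weights this is the usual condition that $f$ extend to an endomorphism of $\PP^n$ of degree $d$. The condition on linear terms is automatic unless $w_j=dw_i$ for some $i,j$. Every nonlinear polynomial in one variable is regular, and so is $P_{\mf g}^k$ for every $k\ge2$. We call $f$ \emph{indecomposable} if no field lies strictly between $\C(f)=\C(f_1,\ldots,f_n)$ and $\C(\mb x)$.\\

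The following notation is used throughout for a regular mapping $f$.

$|w|$ is the sum of the weights and $w_{\min}$ is the least of them.

$X$ and $Y$ are the copies of $\PP(1,w_1,\ldots,w_n)$ containing the source and the target of $f$, and $B_X$, $B_Y$ are their divisors at infinity. The divisor $B_X$ is ample and generates the class group, $K_X+B_X\sim-|w|B_X$, and $\deg_w$ is the order of the pole along $B_X$. The same holds on $Y$. The mapping extends to a finite morphism $f:X\to Y$ of degree $d^n$ with $f^*B_Y=dB_X$.

$E$ is the Galois closure of $\C(\mb x)/\C(f)$, $G$ is its Galois group, and $H$ is the subgroup fixing $\C(\mb x)$. The group $G$ acts faithfully on $\Omega=G/H$, and this action is primitive exactly when $f$ is indecomposable.

$Z$ is the normalization of $Y$ in $E$, $B$ is the reduced preimage of $B_Y$, and $Z^\circ=Z\setminus B$. A prime divisor $\Theta$ on $Z$ is \emph{interior} if $\Theta\not\subset B$. Its inertia group, which is cyclic, is $I_\Theta\subset G$.

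The degree of a divisor $\Theta$ on $Z$ is $\deg\Theta=(\Theta\cdot B^{n-1})/B^n$. For $u\in E^*$, the height $\hgt(u)$ is the degree of the divisor of zeros of $u$, or equally of its divisor of poles.\\

These varieties fit into the following diagram.
\[
\begin{CD}
Z @>{/H}>> X\\
@| @VV{f}V\\
Z @>{/G}>> Y
\end{CD}
\]
Our task is to show that $Z^\circ$ is a torus. The main result reads as follows.

\begin{theorem}\label{main}
Let $n\ge2$, and let $f$ be a polynomial mapping in $n$ variables over a number field which is exceptional, indecomposable and regular of degree $d$. Then $d$ is a prime, $d\ge5$, and
\[ f=\alpha\circ P_{\mf g}^d\circ\beta \]
for a simple complex Lie algebra $\mf g$ of rank $n$ and polynomial automorphisms $\alpha,\beta$ of $\C^n$.

Moreover, there is a dominant $\lambda\in L$ such that the numbers $\omega_i(\lambda)$ are the weights $w_i$ in some order, and the $i$-th components of $\alpha^{-1}$ and $\beta$ have weighted degree $\omega_i(\lambda)$.
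\end{theorem}

We postpone the proof and first draw two consequences. The first shows that, for equal weights, the list of Lidl and Wells lacks just one series.

\begin{corollary}
Let $n\ge2$, and let $f$ be an indecomposable exceptional polynomial mapping which extends to an endomorphism of $\PP^n$ of degree $d\ge2$. Then $d$ is prime, and $f$ is $P_{A_n}^d$ or $P_{C_n}^d$ up to affine changes of coordinates over $\C$ in the source and the target.
\end{corollary}
\begin{proof}
All weights are $1$, so $\alpha$ and $\beta$ are affine and $\lambda$ is the sum of the simple coroots $\gamma_i^\vee$. This sum is dominant only if $\sum_{i\ne j}|\gamma_j(\gamma_i^\vee)|\le2$ for every $j$. That happens only in types $A_n$ and $C_n$.
\end{proof}

\begin{corollary}
Let $n\ge2$, and suppose that $d>|W|+1$ for all Weyl groups $W$ of rank $n$. Indecomposable exceptional mappings in $n$ variables which are regular of degree $d$ exist if and only if $d$ is prime. In that case they are, up to polynomial changes of coordinates over $\C$, exactly the mappings $P_{\mf g}^d$ with $\mf g$ simple of rank $n$.
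\end{corollary}
\begin{proof}
It remains to check the three properties for $P_{\mf g}^d$ when $d$ is prime. Take weights proportional to $\omega_i(\lambda)$, with $\lambda\in L$ strictly dominant. Since $m_{d\omega_i}-m_{\omega_i}^d$ involves only weights below $d\omega_i$, the leading forms are $x_i^d$, and the mapping is regular. Its monodromy group is $(L/dL)\rtimes W$. This is primitive, because the reflection representation stays irreducible modulo a prime not dividing $|W|$. Finally, Theorem~\ref{known} applies to every prime $p$ which is a primitive root modulo $d$.
\end{proof}

The proof of Theorem~\ref{main} has three stages. Group theory shows that $G$ is an affine group over $\F_d$. Birational geometry then shows that $K_Z+B$ is trivial and that $H$ is generated by reflections. Finally, each reflection yields a function on $Z$, and these functions turn out to be units forming a root system. Unlike the dynamical characterizations of such mappings (see \cite{DS}), the argument uses no iterates and no commuting mapping.

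Several ideas come from earlier work. The translation into group theory is Fried's, and the use of group factorizations arising from the point at infinity follows \cite{FGS}. The search for an invariant log canonical centre is in the spirit of \cite{PS,dFKX}, and the passage from disjoint divisors to a pencil is in the spirit of \cite{Totaro}. The classification of finite simple groups enters only through Lemma~\ref{affine}. For singularities of pairs we follow \cite{KM}.

In the lemmata below, $f$ satisfies the hypotheses of Theorem~\ref{main}.

\begin{lemma}\label{frob}
There are an element $c\in G$ and an automorphism $a$ of $E$, preserving $\C$ and fixing $x_1,\ldots,x_n$, with the following properties.
\begin{enumerate}
\item The automorphism $a$ normalizes $G$ and $H$, and stabilizes no orbit of $G$ on $\Omega\times\Omega$ except the diagonal.
\item The element $c$ generates the inertia group of a component of $B$. All its cycles on $\Omega$ have length $d$, and its centralizer in $G$ is transitive.
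\item The automorphism $a$ normalizes $\langle c\rangle$.
\end{enumerate}
Furthermore $d$ is odd, and the pullbacks of $B_X$ and $B_Y$ to $Z$ are $B$ and $dB$.
\end{lemma}
\begin{proof}
The components of the variety $f(\mb x)=f(\mb x')$ have dimension $n$ and correspond to the orbits of $G$ on $\Omega\times\Omega$. They are defined over a finite Galois extension $\K'$ of $\K$. For almost all $\mf p$ their reductions are distinct and geometrically irreducible, and the Frobenius mapping permutes these reductions as a Frobenius element $\tau\in\mathrm{Gal}(\K'/\K)$ permutes the components. Choose $\mf p$ of large norm such that $f$ permutes $\F_{\mf p}^n$. If $\tau$ stabilized a component other than the diagonal, the Lang--Weil estimate would give two points of $\F_{\mf p}^n$ with the same image. Extend $\tau$ to $\C$, then to $\C(\mb x)$ by fixing the variables, and then to an automorphism $a$ of $E$. This gives (1), and (1) holds for every element of $aH$.

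The only prime divisor of $X$ over $B_Y$ is $B_X$, and its ramification index is $d$. Hence the decomposition group of a component of $B$ is transitive on $\Omega$, and the inertia group $\langle c\rangle$ has orbits of length $d$. The inertia group is central in the decomposition group, since $\C$ contains all roots of unity. This gives (2). It also shows that $Z\to X$ is unramified along $B$, which gives the pullbacks.

The group $H$ is transitive on the components of $B$. We may therefore change $a$ within $aH$ so that it preserves the chosen component, and then (3) holds. If $d$ were even, $a$ would commute with $c^{d/2}$ and so fix the two points $H$ and $c^{d/2}H$ of $\Omega$, contrary to (1).
\end{proof}

\begin{lemma}\label{affine}
The group $G$ has a regular elementary abelian normal subgroup.
\end{lemma}
\begin{proof}
Suppose not. Since $|\Omega|$ is odd and nonabelian simple groups have even order, the O'Nan--Scott theorem \cite{LPS88} leaves one possibility. We have $\Omega=\Delta^k$ with $k\ge1$ and $T^k\le G\le G_0\wr S_k$, where $G_0$ is a primitive almost simple group on $\Delta$ with socle $T$. Moreover $G$ is transitive on the coordinates, and the stabilizer of a coordinate induces $G_0$ on it.

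Let $D$ be the centralizer of $c$. As $D$ is transitive, the number of coordinates in which $\omega$ and $c\omega$ differ does not depend on $\omega\in\Omega$. If $c$ had a cycle of length $m\ge2$ on the coordinates, we could choose the entries of $\omega$ along it so as to produce at most one difference, or so as to produce $m$ differences. Hence $c=(c_1,\ldots,c_k)$, and we may assume $c_1\ne1$.

The stabilizer in $D$ of the first coordinate is transitive on $\Delta$. Otherwise, take a nonempty proper invariant subset and transport it by $D$ to every coordinate in the $D$-orbit of the first. The number of entries of $\omega$ lying in these subsets would be a nonconstant $D$-invariant function. Thus a power $c_0$ of $c_1$ has odd prime order, and its centralizer $C$ in $G_0$ is transitive on $\Delta$.

Some element of $aH$ normalizes the first factor of $T^k$, and so induces a permutation $b$ of $\Delta$ normalizing $G_0$. Let $\mathcal O$ be a nondiagonal orbit of $G_0$ on $\Delta\times\Delta$. The pairs of points of $\Omega$ whose first entries lie in $\mathcal O$ and whose other entries agree belong to a single $G$-orbit. So $b$ does not stabilize $\mathcal O$, by Lemma~\ref{frob}(1).

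Guralnick, M\"uller and Saxl classified the primitive almost simple groups $\langle G_0,b\rangle$ with this property \cite[Theorem~1.5]{GMS}. The group $T$ is of Lie type. In characteristic $2$, none of the point stabilizers in their list has odd index. In odd characteristic $p$, their list says that the point stabilizer $T_0$ in $T$ is one of the following:
\begin{enumerate}
\item[(a)] the centralizer of a field automorphism of odd prime order;
\item[(b)] a dihedral group of order $q\pm1$ in $T=\mathrm{PSL}_2(q)$, where $q=p^e\ge9$.
\end{enumerate}

In case (a), $T_0$ is maximal in $T$ \cite{BGL}. The group $CT$ is then the product of its point stabilizer, which is maximal, and a maximal subgroup containing $C$. Neither factor contains $T$. All such factorizations are listed in \cite[Theorems~A and~B]{LPS90}, and in none of them does a factor meet $T$ in a subgroup of type (a).

In case (b), the element $c_0\in\mathrm{P\Gamma L}_2(q)$ is unipotent, semisimple, or conjugate to a field automorphism. Its centralizer in $\mathrm{PGL}_2(q)$ has order at most $q+1$ in each case. Hence $|C|\le e(q+1)<q(q-1)/2\le|\Delta|$, which is impossible.
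\end{proof}

We identify $\Omega$ with this normal subgroup $V$, a vector space over $\F_\ell$ for an odd prime $\ell$. Then $G=V\rtimes H$, the group $H\subset\mathrm{GL}(V)$ is irreducible, and every nontrivial normal subgroup of $G$ contains $V$. The automorphism $a$ acts linearly on $V$, and Lemma~\ref{frob}(1) becomes
\begin{equation}\label{exc}
\text{no element of $aH$ has the eigenvalue $1$ on $V$.}
\end{equation}
Equivalently, $a$ stabilizes no $H$-orbit of nonzero vectors in $V$ or in its dual $V^*$.

\begin{lemma}\label{prime}
We have $d=\ell$ and $\dim V=n$. Moreover $a$ has an eigenvalue in $\F_\ell$.
\end{lemma}
\begin{proof}
Since $|V|=d^n$, the degree $d$ is a power of $\ell$. Write $c(x)=ux+v$, where $u$ is unipotent and $v\ne0$, and let $aca^{-1}=c^m$. The span $U_0=\F_\ell[u]v$ of the points $c^j(0)$ is stable under $a$. So is $U_j=(u-1)^jU_0$, because $aua^{-1}=u^m$. We have $av=c^m(0)\equiv mv\pmod{U_1}$, and therefore
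\[ a(u-1)^jv=(u^m-1)^jav\equiv m^{j+1}(u-1)^jv\pmod{U_{j+1}}. \]
Thus $m^{j+1}$ is an eigenvalue of $a$ whenever $(u-1)^jv\ne0$. In particular $m$ is one. If $d\ne\ell$, then $(u-1)^{\ell-1}v=c^\ell(0)\ne0$. Taking $j=\ell-2$ gives the eigenvalue $m^{\ell-1}=1$, contrary to \eqref{exc}.
\end{proof}

We now turn to the geometry of $Z$.

\begin{lemma}\label{nofix}
No nonempty irreducible closed subset of $B$ is stable under $G$.
\end{lemma}
\begin{proof}
Let $Q$ be such a subset. The normal subgroup of $G$ fixing $Q$ pointwise contains a conjugate of $c$, so it contains $V$. Regard $x_1,\ldots,x_n$ as homogeneous coordinates on $B_X$. Among those which do not vanish identically on the image $\bar Q$ of $Q$, choose $x_j$ of least weight.

Near the generic point of $Q$, the divisor of $x_j$ is $-w_jB$, and the same holds for its conjugates. Hence $v\mapsto(vx_j/x_j)|_Q$ is a character of $V$. It is invariant under $H$, so it is trivial. It follows that the average
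\[ \bar x=\ell^{-n}\sum_{v\in V}vx_j \]
satisfies $\bar x/x_j=1$ on $Q$.

Now $\bar x$ is $G$-invariant and regular on $Z^\circ$, so it is a polynomial in $f_1,\ldots,f_n$. As a polynomial in $\mb x$ it has weighted degree $w_j$, and its leading form does not vanish on $\bar Q$. This form is a polynomial in $F_1,\ldots,F_n$. So some $F_i$ with $dw_i\le w_j$ has a monomial which does not vanish on $\bar Q$. Each variable in that monomial has weight at least $w_j$. The monomial is therefore linear, contrary to the definition of regularity.
\end{proof}

Fix a $G$-equivariant log resolution $\pi:\hat Z\to Z$ of $(Z,B)$, and let $\hat B$ be the reduced preimage of $B$.

\begin{lemma}\label{cy}
We have $K_Z+B\sim_\Q0$, and $Z$ is a klt Fano variety. The variety $\hat Z\setminus\hat B$ has logarithmic Kodaira dimension $0$. If $\Theta$ is interior, then the nontrivial elements of $I_\Theta$ all have the same fixed set in $V$, and this set is an affine hyperplane.
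\end{lemma}
\begin{proof}
Put $R_X=\sum(|I_\Theta\cap H|-1)\Theta$ and $R_Y=\sum(|I_\Theta|-1)\Theta$, where the sums run over the interior prime divisors. The Hurwitz formula gives
\[ K_Z+B\sim R_X-|w|B\sim R_Y-\ell|w|B. \]
The divisor $R_Y$ is $G$-invariant, so $K_Z+B\sim_\Q\kappa B$ for some $\kappa\in\Q$. The degree of $R_X$ is unchanged if $H$ is replaced by the stabilizer of another point of $V$. Averaging over all points, we get
\begin{equation}\label{rh}
\kappa+|w|=\sum_\Theta\deg\Theta\sum_{1\ne g\in I_\Theta}\frac{|\mathrm{Fix}_V(g)|}{\ell^n}\le\frac{\deg R_Y}{\ell}=\frac\kappa\ell+|w|.
\end{equation}
Thus $\kappa\le0$, with equality only if every $g$ in the sum fixes a hyperplane.

We claim that $K_{\hat Z}+\hat B$ is pseudo-effective. Suppose it is not. Then a $G$-equivariant minimal model program for this divisor, with scaling of an ample divisor, ends in a Mori fibre space $(Z',B')\to M$. This is \cite[Corollary~1.3.3]{BCHM} in its equivariant form \cite{Prokhorov}, after the usual perturbation to a klt pair by a small ample divisor. A general fibre $(F,B_F)$ is a log canonical pair with $-(K_F+B_F)$ ample. Also $B_F\ne0$, because $\hat B$ is big and hence so is $B'$.

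For such a pair, an intersection of log canonical centres is a union of centres, and $H^1(F,\mathcal I)=0$ for the ideal sheaf $\mathcal I$ of any union of centres \cite[Theorems~8.1 and~9.1]{Fujino}. So every union of centres is connected, and $(F,B_F)$ has a unique minimal centre. Hence, among the centres of $(Z',B')$ which dominate $M$, there is a unique one of least dimension. It is stable under $G$. Discrepancies strictly increase wherever a step of the program is not an isomorphism, so this centre is the birational transform of a $G$-stable stratum of $\hat B$. The image of that stratum in $Z$ contradicts Lemma~\ref{nofix}. This proves the claim.

Pushing forward to $Z$ gives $\kappa\ge0$. So $\kappa=0$, equality holds in \eqref{rh}, and the assertion about $I_\Theta$ follows. Write
\[ K_{\hat Z}+\hat B=\pi^*(K_Z+B)+R, \]
with $R$ contracted by $\pi$. Then $R$ is pseudo-effective, hence effective \cite[Corollary~13]{KL}. This gives the logarithmic Kodaira dimension. The divisor $K_{\hat Z}-\pi^*K_Z=R+\pi^*B-\hat B$ has all coefficients greater than $-1$, so $Z$ is klt. Finally, $-K_Z\sim_\Q B$ is ample.
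\end{proof}

Since $\C^n$ is simply connected, purity of the branch locus shows that $G$ is generated by the groups $I_\Theta$ with $\Theta$ interior. Each of them is conjugate into $H$ by a translation. So $H$ is generated by those which it contains. A nontrivial linear mapping fixing a hyperplane is either a transvection or semisimple. In the latter case we call it a reflection.

\begin{lemma}\label{five}
The group $H$ contains no transvection, and $\ell\ge5$.
\end{lemma}
\begin{proof}
Suppose that the transvections in $H$ generate a nontrivial group $H_0$. By Clifford's theorem, $V$ is a direct sum of nontrivial irreducible $H_0$-modules $V_j$. Each transvection acts nontrivially on just one summand. So the $V_j$ are pairwise nonisomorphic, $H$ permutes them transitively, and $a$ permutes them. By McLaughlin's theorem \cite{McL}, an irreducible group generated by transvections over $\F_\ell$, with $\ell$ odd, is special linear or symplectic. It is thus transitive on nonzero vectors. Hence the nonzero vectors of $\bigcup V_j$ form an $H$-orbit stable under $a$, contrary to \eqref{exc}.

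Now suppose $\ell=3$. Write the reflections in $H$ as $s_i=1-v_i\otimes\chi_i$ with $\chi_i(v_i)=2$, and put $p_{ij}=\chi_i(v_j)$ and $\epsilon_{ij}=p_{ij}p_{ji}$. If $p_{ij}\ne0=p_{ji}$, then $(s_is_j)^2$ is a transvection. So $p_{ij}$ and $p_{ji}$ vanish together. Join $i$ and $j$ by an edge with sign $\epsilon_{ij}$ when they do not vanish.

We claim that the product of the signs along every closed walk is $1$. Let $1,2,\ldots,m$ be a shortest counterexample. Then $m\ge3$ and the walk has no chord. The reflection $s_{2'}=s_1s_2s_1$ has $v_{2'}=v_2-p_{12}v_1$ and $\chi_{2'}=\chi_2-p_{21}\chi_1$. If $m=3$, the numbers
\[ p_{32'}=p_{32}-p_{31}p_{12},\qquad p_{2'3}=p_{23}-p_{21}p_{13} \]
vanish together, and in $\F_3$ this says that $\epsilon_{12}\epsilon_{23}\epsilon_{31}=1$. If $m\ge4$, then $\epsilon_{2'3}=\epsilon_{23}$ and $\epsilon_{m2'}=\epsilon_{m1}\epsilon_{12}$, so $2',3,\ldots,m$ is a shorter counterexample. This proves the claim.

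Consequently there are signs $\delta_i$ with $\delta_ip_{ij}=\delta_jp_{ji}$. The rule $(v_i,v_j)=\delta_ip_{ij}$ defines a nonzero $H$-invariant symmetric form on $V$. It is nondegenerate and unique up to sign, since an irreducible group containing a reflection is absolutely irreducible. So $a$ multiplies it by $\pm1$.

If the multiplier is $-1$, the eigenvalues of $a$ are stable under $t\mapsto-1/t$. One of them is $\pm1$ by Lemma~\ref{prime}, so $1$ is an eigenvalue. If the multiplier is $1$, then $a$ and $as_1$ are orthogonal transformations with opposite determinants. An orthogonal transformation without the eigenvalue $1$ has determinant $(-1)^n$, so one of the two has that eigenvalue. Both cases contradict \eqref{exc}.
\end{proof}

Put $\zeta=e^{2\pi i/\ell}$. We call $u\in E^*$ an \emph{eigenfunction} with character $\chi\in V^*$ if $vu=\zeta^{\chi(v)}u$ for all $v\in V$. The next lemma constructs the functions which, on the torus $\mf h/L$, are exponentials of roots.

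\begin{lemma}\label{pencil}
Let $\Theta$ be an interior prime divisor with $1\ne I_\Theta\subset H$. Then $I_\Theta=\langle s\rangle$ has order $2$, and there is an eigenfunction $\xi$ with the following properties.
\begin{enumerate}
\item The kernel of its character is the hyperplane fixed by $s$, and $s\xi=1/\xi$.
\item The divisor of zeros of $\xi-1$ is reduced and contains $\Theta$. All its components are interior and have inertia group $\langle s\rangle$.
\end{enumerate}
The construction determines $\xi$ from $s$ up to inversion and a constant factor, compatibly with the actions of $H$ and $a$.
\end{lemma}
\begin{proof}
For $0\ne\chi\in V^*$ and $j\in\F_\ell$, let $M_{\chi,j}$ be the sum of the interior prime divisors whose inertia group has fixed set $\{\chi=j\}$. Consider the class
\[ N_\chi=\sum_j\zeta^jM_{\chi,j}\in\mathrm{Cl}(Z)\otimes\C. \]
The sum of the classes $N_\chi$ over an $H$-orbit comes from $X$. It is therefore a multiple of $B$, and is invariant under $V$. But $V$ acts on the summands through distinct nontrivial characters. So $N_\chi=0$ for every $\chi$.

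Now let $\ker\chi$ be the hyperplane fixed by $I_\Theta$, and write $M_j=M_{\chi,j}$. We have shown that $\sum_j\zeta^{tj}M_j=N_{t\chi}$ is trivial for all $t\in\F_\ell^*$. Hence the divisors $M_j$ are $\Q$-linearly equivalent to one another. Choose $m>0$ and functions $g_j$ with $\dv g_j=m(M_j-M_0)$.

We show that the $g_j$ generate a field of transcendence degree one. Let $S\subset Z$ be the preimage of a general complete intersection surface in $Y$, or $S=Z$ if $n=2$. It is a $G$-stable klt surface, so it has quotient singularities. Suppose that $p\in S$ lies on two of the divisors $M_j$. The stabilizer $G_p$ then contains two elements acting on the values of $\chi$ as nontrivial homotheties with different centres, since there are no transvections. Their commutator permutes all the $M_j$ cyclically.

Write the germ of $S$ at $p$ as $\C^2/\Gamma$, with $\Gamma$ acting freely off the origin. The lifts of the elements of $G_p$ form a finite group, which we may take to be linear. Each branch of the preimage of $M_j$ is fixed pointwise by a nontrivial element of this group, so it is a line. Different $j$ give different lines, and the number of lines is the same for all $j$.

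At every such $p$, blow up the origin of $\C^2$ and divide by $\Gamma$. On the resulting normal surface the strict transforms $M_j'$ are pairwise disjoint, and $g_j$ has divisor $m(M'_j-M'_0)$. So $g_1$ is a morphism to $\PP^1$. For $j\ne0,1$ it has no zero or pole on $M_j'$, and is constant on each component of $M_j'$. A general fibre of $g_1$ therefore misses $M_0'$ and $M_j'$, and $g_j$ is constant on its components. Thus $dg_1\wedge dg_j$ vanishes on $S$. As $S$ is general, it vanishes on $Z$.

The algebraic closure of $\C(g_1)$ in $E$ is the function field of a curve, and contains every $g_j$. A resolution of a klt Fano variety has no nonzero holomorphic $1$-form, so the curve is rational. Write the field as $\C(\xi)$. It is stable under $V$ and $I_\Theta$, since these groups permute the $M_j$. By a fibre we mean the divisor of zeros of some $\xi-t$ or of $1/\xi$. The formula for $\dv g_j$ shows that each $M_j$ is a union of supports of fibres, and that each of these fibres is a multiple of a reduced divisor.

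An elementary abelian $\ell$-subgroup of $\mathrm{PGL}_2(\C)$ is cyclic, and the elements of $V\setminus\ker\chi$ move $M_0$. So we can take for $\xi$ an eigenfunction whose character is a nonzero multiple of $\chi$. This determines $\xi$ up to inversion and a constant factor. A generator $s$ of $I_\Theta$ therefore sends $\xi$ to a multiple of $\xi^{\pm1}$, and sends $\chi$ to $\pm\chi$. Being a reflection, $s$ has order $2$ and inverts $\xi$ up to a constant. It is the only involution in $H$ fixing $\ker\chi$, because there are no transvections. So it generates the inertia group of every component of $M_0$. The fibre containing $\Theta$ lies over a fixed point of $s$ in $\PP^1$. After scaling $\xi$, we have $s\xi=1/\xi$ and this fixed point is $\xi=1$.

It remains to show that this fibre has multiplicity $m_0=1$. The fibres over all the points $\zeta^j$ have the same multiplicity. Adjoin to $E$ the $m_0$-th roots of the functions $(\xi-\zeta^j)/(\xi-1)$. The corresponding cover of $Z$ is \'etale in codimension one, so it is again a klt Fano variety. Its function field contains that of a Galois cover of $\PP^1$ with $\ell\ge5$ branch points of order $m_0$. If $m_0>1$, this curve has positive genus, which is impossible.
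\end{proof}

We call the functions $\xi$ of Lemma~\ref{pencil} \emph{root functions}. Their classes in $E^*/\C^*$ form a finite set $\Sigma$, stable under inversion, under $H$ and under $a$.

\begin{lemma}\label{relation}
Let $\xi$ be a root function with reflection $s$, and let $\mathcal F$ be the divisor of zeros of $\xi-1$. Then $\hgt(\xi)\le w_{\min}$. If $\eta$ is a root function with $\hgt(\eta)\le\hgt(\xi)$, then $s\eta=\eta\xi^k$ for some integer $k$, and $\eta$ has even order along every component of $\mathcal F$.
\end{lemma}
\begin{proof}
We have $\hgt(\xi)=\deg\mathcal F$. A variable of least weight is not a polynomial in $f_1,\ldots,f_n$. By primitivity its stabilizer is $H$, so it has a conjugate $x'$ with $sx'\ne x'$. The function $x'-sx'$ vanishes along $\mathcal F$, and its divisor of poles is at most $w_{\min}B$. This proves the first assertion.

The character of $s\eta/\eta$ is a multiple of that of $\xi$. So there is an integer $k$ with $|k|\le(\ell-1)/2$ such that
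\[ g=\frac{s\eta}{\eta\,\xi^k} \]
is invariant under $V$. Along a component $\Theta$ of $\mathcal F$, the involution $s$ acts trivially on the residue field and by $-1$ on the conormal direction. Hence $g$ takes the value $(-1)^{\ord_\Theta\eta}$ on $\Theta$. Let $o$ be the total degree of the components for which $\ord_\Theta\eta$ is odd.

The divisor $\mathcal F$ has $\ell$ translates under $V$, no two with a common component. The divisors of $\eta$ and $s\eta$ are $V$-invariant and agree along the components of $\mathcal F$, so they agree along the components of all the translates. These components cancel in $s\eta/\eta$. Therefore
\[ \hgt(g)\le2\hgt(\eta)-\ell o+\tfrac{\ell-1}{2}\hgt(\xi). \]
On the other hand, $g-1$ vanishes along the components of even order and their translates. If $g\ne1$, this gives
\[ \hgt(g)=\hgt(g-1)\ge\ell\,(\hgt(\xi)-o). \]
The two inequalities imply $\frac{\ell+1}2\hgt(\xi)\le2\hgt(\eta)$, which is false for $\ell\ge5$. So $g=1$, and then all the orders are even.
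\end{proof}

Let $\Sigma_0\subset\Sigma$ be an $H$-orbit of least height. It generates a lattice $\Lambda_0\subset E^*/\C^*$, which we write additively. Taking characters gives an $H$-equivariant mapping $\Lambda_0\to V^*$, and this is onto because $V^*$ is irreducible. Hence $H$ acts faithfully on $\Lambda_0$, and the rank $r$ of $\Lambda_0$ is at least $n$.

By Lemma~\ref{relation}, the generators $s$ of $H$ act on $\Lambda_0\otimes\R$ as reflections. This space is spanned by $\Sigma_0$, a single orbit of root vectors. So $H$ is an irreducible Weyl group of rank $r$, and $\Sigma_0$ is proportional to the set of its roots of one length. In particular $\Sigma_0$ is a root system of one of the types in the table below. There $\rho$ is the least proportion of the roots lying outside a hyperplane, which is read off from the largest parabolic subsystem.
\[
\begin{array}{c|cccccc}
\Sigma_0 & rA_1 & A_r & D_r\ (r\ge4) & E_6 & E_7 & E_8\\ \hline
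\rho & 1/r & 2/(r+1) & 2/r & 4/9 & 3/7 & 19/40
\end{array}
\]

\begin{lemma}\label{unit}
The functions in $\Sigma_0$ are units on $Z^\circ$.
\end{lemma}
\begin{proof}
Suppose that $\ord_\Theta$ is nonzero on $\Lambda_0$ for some interior prime divisor $\Theta$. Put $e=|I_\Theta|$, which is $1$ or $2$, and let $\Theta^G$ be the sum of the distinct conjugates of $\Theta$. If the image of $\Theta$ in $Y$ has the irreducible equation $\phi$, then
\[ \dv\phi(f)=e\,\Theta^G-\ell\deg_w(\phi)B. \]
Thus $e\deg\Theta^G\ge\ell w_{\min}$.

Since $\Sigma_0=-\Sigma_0$, at least $\rho|\Sigma_0|/2$ of the functions in $\Sigma_0$ vanish along each conjugate of $\Theta$. They vanish to order at least $e$, by the parity assertion in Lemma~\ref{relation}. Adding up the divisors of zeros, and using the height bound in the same lemma, we get
\[ |\Sigma_0|\,w_{\min}\ge\sum_{\eta\in\Sigma_0}\hgt(\eta)\ge\tfrac12\rho\,|\Sigma_0|\,\ell\,w_{\min}. \]
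So $5\le\ell\le2/\rho$. The table leaves three cases:
\begin{itemize}
\item $\Sigma_0=A_r$ with $\ell\le r+1$, and $H=W(A_r)$;
\item $\Sigma_0=D_r$ with $\ell\le r$, and $H=W(D_r)$ or $W(B_r)$;
\item $\Sigma_0=rA_1$ with $\ell\le2r$, and $H=W(B_r)$.
\end{itemize}
In each case $H$ has at most two orbits on $\Sigma$, and two orbits have different sizes. So $a$ preserves $\Sigma_0$. In the standard coordinates $e_j$, it acts on $\Lambda_0$ as plus or minus a permutation in the first case, and as a signed permutation in the other two. Define $\mu\in\Lambda_0$ by
\[ \mu=\sum_{j=1}^{(\ell-1)/2}j\,(e_j-e_{\ell-j})\quad\text{in the first two cases},\qquad
\mu=\sum_{j=1}^{(\ell-1)/2}j\,e_j\quad\text{in the third}. \]
In the first two cases, the coordinates of $\mu$ modulo $\ell$ are the nonzero residues, each taken once, together with at least one zero. In the third case, the nonzero coordinates are the nonzero residues up to sign, each taken once. It follows that the $H$-orbit of $\mu$ in $\Lambda_0/\ell\Lambda_0$ is stable under $a$ and under all nonzero scalars.

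The image $\bar\mu$ of $\mu$ in $V^*$ is nonzero. Indeed, for a suitable reflection $s$, the vector $\mu-s\mu$ is a root or twice a root, and roots have nonzero characters. The mapping $\Lambda_0\to V^*$ commutes with $a$ up to the scalar by which $a$ acts on the $\ell$-th roots of unity. Hence $a$ stabilizes the orbit $H\bar\mu$, contrary to \eqref{exc}.
\end{proof}

We can now assemble the proof of the theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Lemmas~\ref{prime} and~\ref{five} show that $d=\ell$ is a prime and $\ell\ge5$.

Let $\Lambda$ be the group of units on $Z^\circ$ modulo constants, and let $\T$ be the torus with character lattice $\Lambda$. Since $\hat Z$ has no nonzero holomorphic $1$-form, the mapping $\hat Z\setminus\hat B\to\T$ given by a basis of units is the quasi-Albanese mapping. By a theorem of Kawamata, the quasi-Albanese mapping of a smooth variety of logarithmic Kodaira dimension $0$ is dominant with irreducible general fibres \cite{Kawamata}, \cite[Theorem~1.2]{FujinoAlb}. This applies by Lemma~\ref{cy}, so $\Lambda$ has rank at most $n$. By Lemma~\ref{unit} it contains $\Lambda_0$, which has rank $r\ge n$. Hence both ranks are $n$, and $Z^\circ\to\T$ is birational.

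Let $\vartheta$ be the pullback of an invariant volume form on $\T$. It has at most logarithmic poles along $B$, so $\dv\vartheta+B$ is effective. It has degree zero by Lemma~\ref{cy}, so $\dv\vartheta=-B$. Thus $Z^\circ\to\T$ is a local isomorphism at the generic point of each prime divisor. The coordinate ring of the normal affine variety $Z^\circ$ is therefore an intersection of localizations of the factorial ring $\C[\Lambda]$ at primes of height one. No such prime is omitted, since its generator would be a further unit on $Z^\circ$. We conclude that $Z^\circ=\T$.

An automorphism of the variety $\T$ is a group automorphism followed by a translation. The group $V$ acts trivially on $\Lambda\otimes\Q=\Lambda_0\otimes\Q$, so it acts by translations. Having order $\ell^n$, it is the full $\ell$-torsion subgroup of $\T$. The group $H$ acts on $\Lambda$ as an irreducible Weyl group.

Write $\T=\mf h/L$, where $L$ is the cocharacter lattice and $\mf h=L\otimes\C$. Let $\tilde H$ be the group of all lifts of elements of $H$ to $\mf h$. Its translation subgroup is $L$, and $\mf h/\tilde H=\C^n$. The reflections in $\tilde H$ generate a normal subgroup, and the quotient of $\mf h$ by that subgroup is a connected cover of $\C^n$, unramified outside an algebraic subset of codimension at least two. The complement of such a subset is simply connected. So $\tilde H$ is generated by reflections.

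The group $\tilde H$ acts on $\mf h/(L\otimes\R)$ through a finite group, and so fixes a point there. After moving the origin, $\tilde H$ is a discrete cocompact reflection group of $L\otimes\R$ with irreducible linear part. With the origin at a special point, such a group is the affine Weyl group of a reduced irreducible root system \cite[VI, \S2.5]{Bourbaki}. Thus $\tilde H=L\rtimes W$, where $L$ and $W$ are the coroot lattice and the Weyl group of a simple Lie algebra $\mf g$ of rank $n$. The lifts of the elements of $G$ form the group $\ell^{-1}L\rtimes W$.

Consequently $\varPhi_{\mf g}(z)$ is a system of polynomial coordinates $\beta$ on the source $\T/H$ of $f$, and $\varPhi_{\mf g}(\ell z)$ is a system of polynomial coordinates $\alpha^{-1}$ on the target $\T/G$. By the definition of $P_{\mf g}^\ell$, we have $f=\alpha\circ P_{\mf g}^\ell\circ\beta$.

Finally, $\vartheta$ has a pole along each component of $B$, so these components define toric valuations. For a suitable component, the order of the pole of $\sum c_\nu e^{2\pi i\nu(z)}$ is the largest $\nu(\lambda)$ with $c_\nu\ne0$, where $\lambda\in L$ is dominant. Hence $\deg_w\sum c_\mu m_\mu$ is the largest $\mu(\lambda)$ with $c_\mu\ne0$. Counting polynomials of each weighted degree gives
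\[ \prod_i\bigl(1-t^{\omega_i(\lambda)}\bigr)^{-1}=\prod_i\bigl(1-t^{w_i}\bigr)^{-1}. \]
So the numbers $\omega_i(\lambda)$ are the weights, and $\beta_i=m_{\omega_i}$ has weighted degree $\omega_i(\lambda)$. The $i$-th component of $\alpha^{-1}\circ f$ is $m_{\ell\omega_i}$, of weighted degree $\ell\omega_i(\lambda)$. Composition with $f$ multiplies weighted degrees by $\ell$, and the assertion about $\alpha^{-1}$ follows.
\end{proof}

Regularity cannot be omitted from Theorem~\ref{main}. Let $D_\ell(y,b)$ be the Dickson polynomial of prime degree $\ell\ge5$ with parameter $b$. For any $g\in\Z[x]$, the finite mapping $(x,y)\mapsto(x,D_\ell(y,g(x)))$ permutes $\F_p^2$ whenever $\ell\nmid p^2-1$. It defines a field extension of degree $\ell$, so it is indecomposable. It is not equivalent to any $P_{\mf g}^k$ of rank two, for which that degree is $k^2$.

The theorem also leaves the decomposable mappings unclassified. If a rational function $F_1/F_2$ of degree $d$ permutes $\PP^1(\F_q)$ and $\gcd(d,q-1)=1$, then the pair of binary forms $(F_1,F_2)$ permutes $\F_q^2$. Such a pair is regular and decomposable, and in this way the elliptic examples of \cite{GMS} reappear as polynomial mappings. A description of all regular exceptional mappings in $n$ variables would have to include the exceptional endomorphisms of $\PP^{n-1}$ obtained at infinity. We leave this problem open.

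\end{document}
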